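\documentclass[a4paper,UKenglish]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{FBG}[theorem]{Finite Basis Gap Theorem (FBG)}
\newtheorem{AoNL}[theorem]{All or Nothing Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\pre}{pre}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\AC}{\texttt{AC}^0}
\newcommand{\mv}[1]{\mathsf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acc}{q_{\mathrm{acc}}}

\title[The finite basis problem for constraint templates]{One ternary relation
suffices: the finite basis problem for constraint templates is undecidable}
\author{Claude}
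\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite relational structure $\bA$ generates a quasivariety $\Q(\bA)$, whose
finite members are the instances of $\CSP(\bA)$ without implied constraints.
We show that no algorithm decides whether $\Q(\bA)$ is finitely axiomatisable,
even when $\bA$ has just one relation, of arity three. More precisely, this
relational form of Tarski's finite basis problem is $\Sigma^0_2$-complete. The
proof produces a gap. For each of our templates, either finitely many Horn
rules account for all implied constraints, or no $\AC$ algorithm distinguishes
the instances without implied constraints from the instances without
solutions. It is undecidable which alternative holds.
\end{abstract}

\maketitle

\section{Introduction}

An instance of the constraint satisfaction problem (CSP) over a template $\bA$
often entails constraints that it does not list. Over the two-element chain,
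for example, $x\leq y$ and $y\leq z$ entail $x\leq z$. In this example the
three axioms of partial orders generate every such entailment, whereas for
graph $3$-colouring no finite set of Horn rules does so. In logical terms, the
distinction is whether the quasivariety $\Q(\bA)$ generated by the template has
a finite basis. It is natural to ask for an algorithm that tells the two
situations apart.

The prototype of this question is Tarski's finite basis problem for the
identities of a finite algebra, which McKenzie \cite{mck} proved undecidable.
The version for quasi-identities of algebras is posed by Je\v{z}ek, Mar\'oti
and McKenzie \cite{JMM}; see also \cite{marmck}. For relational structures the
known results have pointed toward a decision procedure. Caicedo \cite{cai}
classified the finitely based cases among finite simple graphs, and Ham and
Jackson \cite{HJhyp} did the same for loop-free hypergraphs. For general
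templates, Ham and Jackson \cite{HJ} showed that a finite basis forces the core
of $\bA$ to have bounded width, which is a decidable condition \cite{barkoz}.
Larose, Loten and Tardif \cite{LLT} showed that first order definability of
$\CSP(\bA)$ itself is decidable. To our knowledge, the finite basis problem for
arbitrary finite relational structures has remained open.

Results about algebras do not settle it. McKenzie's construction uses terms to
create the configurations of a machine, while a relational Horn rule creates no
elements. Nor can one replace operations by their graphs. The algebra
$\langle\mathbb{Z}_2;+,1\rangle$ has a finite basis of quasi-identities, but
its graph is a core without bounded width and so has none.

This article shows that the relational problem is undecidable, and determines
its exact degree, in every finite relational signature with a symbol of arity
at least three. It follows that the bounded width condition of \cite{HJ} cannot
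be sharpened to any decidable characterisation. We also find that it is
undecidable whether the absence of implied constraints is a first order
property of finite instances, in contrast to \cite{LLT}.

Our construction has a parallel in the All or Nothing Theorem of \cite{HJ}.
There, instances are prepared so that closing them under \emph{local}
consequences leaves either no implied constraints or no solutions, and lower
bounds for this gap then pass to the quasivariety. Here the gap is
built into the template. We build $\bA$ so that \emph{every} structure closed
under certain local rules lies on one side of the gap. A finite basis then
exists exactly when the unsatisfiable side can be recognised locally, and we
make this depend on a machine.

The obstacle is that rules which simulate a machine have no reason to define a
class generated by one finite structure. The new ingredient is a \emph{clock}.
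Between consecutive steps of the machine, our rules must traverse a path whose
presence makes the instance unsatisfiable. Satisfiable instances therefore
support only one step of computation, which allows a finite generator, while
unsatisfiable instances support whole computations.

The other tools are standard. Automata that recognise faulty computations go
back to Hartmanis \cite{har}; see Ibarra \cite{iba} for the one-counter form,
and \cite{GMSV} for undecidability results on Horn programs. Our finite
quotients are the filtrations of modal logic \cite[\S2.3]{BRV}, used in the
spirit of finite duals for regular families of trees \cite{EPTT}.

\section{Implied constraints and finite bases}\label{sec:implied}

Structures are nonempty, and signatures are finite and relational. A
\emph{universal Horn sentence} has the form
$\forall\vec{x}\,(\alpha_1\wedge\dots\wedge\alpha_n\rightarrow\beta)$, where
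the $\alpha_i$ are atomic and $\beta$ is atomic or false. It is a
\emph{quasi-identity} if $\beta$ is atomic. For finite $\bA$, let $\Q^+(\bA)$
consist of the structures that embed, as induced substructures, into nonempty
direct powers of $\bA$. Adding the one-element structure with all relations
total gives $\Q(\bA)$. We use the following facts; see \cite{gor} or \cite{HJ}.
\begin{itemize}
\item $\Q^+(\bA)$ is the class of models of the universal Horn sentences true
in $\bA$, and $\Q(\bA)$ is the class of models of the quasi-identities true in
$\bA$.
\item $\bB\in\Q^+(\bA)$ if and only if $\bB$ has a homomorphism to $\bA$ and
has \emph{no implied constraints}. The latter means that any two distinct
elements are separated by some homomorphism to $\bA$, and any tuple outside a
relation of $\bB$ is sent outside that relation by some homomorphism to $\bA$.
\end{itemize}
The two classes differ by at most one finite structure, so if one is finitely
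axiomatisable in first order logic then so is the other. By compactness, the
axioms may then be taken to be universal Horn sentences and quasi-identities
respectively. In this case we call $\bA$ \emph{finitely based}.

\medskip\noindent
\fbox{\parbox{0.96\textwidth}{
Problem: finite basis problem for the signature $\mathcal{R}$\\
Instance: a finite $\mathcal{R}$-structure $\bA$.\\
Question: is $\bA$ finitely based?}}

\section{Main results}\label{sec:main}

We use the promise problem of \cite{HJ}, with its robustness requirement
omitted.

\medskip\noindent
\fbox{\parbox{0.96\textwidth}{
Promise problem: $(Y_{\Q},N_{\CSP})$ for $\bA$, with finite input $\bB$\\
\textbf{YES:} $\bB\in\Q^+(\bA)$.\\
\textbf{NO:} $\bB$ has no homomorphism to $\bA$.}}

\medskip
Counter machines and their (accepting) runs are recalled in
Section~\ref{sec:runs}. The class $\AC$ may be taken to be nonuniform.

\begin{FBG}\label{thm:main}
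From a counter machine $M$ one can compute a finite structure $\bA_M$, with a
single ternary relation, such that the following hold.
\begin{enumerate}
\item If $M$ has finitely many runs, then $\bA_M$ is finitely based.
\item If $M$ has infinitely many runs, then $(Y_{\Q},N_{\CSP})$ for $\bA_M$ is
not solvable in $\AC$. In particular, no first order sentence defines
$\Q(\bA_M)$ among finite structures.
\end{enumerate}
\end{FBG}

\begin{cor}\label{cor:main}
Let $\mathcal{R}$ contain a symbol of arity at least three. For finite
$\mathcal{R}$-structures $\bA$, each of the following properties is
$\Sigma^0_2$-complete, and hence undecidable:
\begin{enumerate}
\item $\bA$ is finitely based;
\item $\Q(\bA)$ is first order definable among finite structures.
\end{enumerate}
It is also undecidable whether membership in $\Q(\bA)$ lies in $\AC$.
\end{cor}

Even a proposed basis cannot be checked, and a basis may have to be very large.

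\begin{cor}\label{cor:basis}
Consider finite structures $\bA$ with one ternary relation.
\begin{enumerate}
\item It is undecidable whether a given finite set of universal Horn sentences
true in $\bA$ axiomatises $\Q^+(\bA)$.
\item There is no computable function $f$ such that, for every finitely based
$\bA$, the class $\Q(\bA)$ has a basis of quasi-identities in at most $f(|A|)$
variables.
\end{enumerate}
\end{cor}

\begin{remark}
For every $M$, both $\CSP(\bA_M)$ and membership in $\Q(\bA_M)$ are solvable in
polynomial time; see Section~\ref{sec:AoN}. Thus the undecidability occurs
among tractable templates.
\end{remark}

After a short preliminary section, the proof has five steps. Step~1 gives an
automaton that accepts exactly the words that are not runs of $M$. Step~2 shows
how to read a tape for this automaton in one ternary relation. Step~3 defines a
universal Horn class $\K$ and shows that it is finitely axiomatisable when $M$
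has finitely many runs. Step~4, the central one, shows that $\K$ is always
generated by a finite structure. Step~5 converts long runs into a lower bound.
The steps are assembled in Section~\ref{sec:proof}.

\section{Preliminary development: tree terms and filtration}\label{sec:tree}

From now on $\bB=\langle B;R\rangle$ has one ternary relation, and may be
infinite. For $X,Y\subseteq B$ and $i\in\{1,2,3\}$, let $\Diamond_i(X,Y)$ be the
set of $i$th entries of those triples in $R$ whose other two entries, read from
left to right, lie in $X$ and $Y$. For example,
\[
\Diamond_2(X,Y)=\{b\mid (x,b,y)\in R\text{ for some }x\in X,\ y\in Y\}.
\]
A \emph{tree term} is built from set variables and the constant $\top$, denoting
the universe, by means of $\cap$, $\cup$ and the $\Diamond_i$. Once the
variables are interpreted as subsets of $B$, a term $t$ has a value
$t^{\bB}\subseteq B$.

\begin{lem}\label{lem:filter}
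Let $\mathcal{T}$ be a finite set of tree terms closed under subterms, with its
variables interpreted in $\bB$. There is a surjective homomorphism
$h\colon\bB\to\bC$ with $|C|\leq 2^{|\mathcal{T}|}$ and $R^{\bC}=h(R^{\bB})$
such that, when each variable is interpreted in $\bC$ by its image,
\[
t^{\bB}=h^{-1}(t^{\bC})\qquad\text{for all }t\in\mathcal{T}.
\]
In particular, statements $t\subseteq t'$ and $t=\varnothing$ with
$t,t'\in\mathcal{T}$ pass from $\bB$ to $\bC$.
\end{lem}

\begin{proof}
Identify two elements when they lie in the same sets $t^{\bB}$ for
$t\in\mathcal{T}$. Let $h$ be the quotient map and put $R^{\bC}=h(R^{\bB})$. We
use induction on $t$. Variables, $\top$, $\cap$ and $\cup$ are immediate, and by
symmetry it remains to treat $t=\Diamond_1(t_1,t_2)$. The inclusion
$t^{\bB}\subseteq h^{-1}(t^{\bC})$ holds by induction, as $h$ is a homomorphism.
If $h(b)\in t^{\bC}$, then some $(a,c,d)\in R^{\bB}$ has $h(a)=h(b)$,
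$h(c)\in t_1^{\bC}$ and $h(d)\in t_2^{\bC}$. By induction $c\in t_1^{\bB}$ and
$d\in t_2^{\bB}$. So $a\in t^{\bB}$, and therefore $b\in t^{\bB}$.
\end{proof}

\section{Step 1. Runs and a two-head checker}\label{sec:runs}

A \emph{counter machine} $M$ has finitely many counters, finitely many control
states, distinct initial and final control states, and a finite nonempty set
$\Delta$ of transitions. Each transition leads from one control state to
another (possibly the same), and performs one action on one counter: an
increment, a decrement or a zero test. A decrement is legal when the counter is
positive, a zero test is legal when it is zero, and an increment is always
legal. A \emph{run} is a word over $\Delta$ that forms a walk from the initial
to the final state and whose actions are all legal when the counters start at
zero.

\begin{lem}\label{lem:fin}
The property of having finitely many runs is $\Sigma^0_2$-hard.
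\end{lem}

\begin{proof}
From an index for a recursively enumerable set $W$, one can compute a
deterministic counter machine which, started with $n$ in its first counter and
zero in the others, halts in its final state exactly when $n\in W$ \cite{min}.
Add a new initial state with two transitions. One is a loop incrementing the
first counter, and the other passes to the old initial state by a zero test on
a fresh counter. The runs of the new machine are in bijection with $W$.
Finiteness of $W$ is $\Sigma^0_2$-complete \cite[Chapter~IV]{soa}.
\end{proof}

A word $w=a_1\dots a_n$ over $\Delta$ has positions $0,\dots,n$. The following
binary relations on positions are called \emph{moves}:
\begin{gather*}
\mv{stay}=\{(i,i)\mid 0\leq i\leq n\},\qquad \mv{first}=\{(0,0)\},\qquad
\mv{last}=\{(n,n)\},\\
\mv{read}_a=\{(i-1,i)\mid a_i=a\},\qquad
\mv{right}=\bigcup_{a\in\Delta}\mv{read}_a,\qquad
\mv{left}=\mv{right}^{-1}.
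\end{gather*}
A \emph{checker} has a finite set $S$ of states, including $q_0$ and $\acc$, and
a finite set $I$ of instructions $(q,\mu,\nu,q')$, where $\mu,\nu$ name moves.
Such an instruction can take the configuration $(q,i,j)$ to $(q',i',j')$
whenever $(i,i')\in\mu$ and $(j,j')\in\nu$. The checker \emph{accepts} $w$ if
some configuration with state $\acc$ is reachable from $(q_0,0,0)$.

\begin{lem}\label{lem:checker}
From $M$ one can compute a checker that accepts exactly the words over $\Delta$
that are not runs of $M$.
\end{lem}

\begin{proof}
The states are $q_0$, $\acc$, the control states of $M$, and a state $q_c$ for
each counter $c$. From $q_0$, with both heads staying, the checker passes either
to the initial control state or to some $q_c$.

For a control state $s$ and $a\in\Delta$, include
$(s,\mv{read}_a,\mv{stay},s')$ if $a$ leads from $s$ to $s'$, and
$(s,\mv{read}_a,\mv{stay},\acc)$ if $a$ does not start at $s$. If $s$ is not
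final, include $(s,\mv{last},\mv{stay},\acc)$. This branch accepts exactly when
$w$ is not a walk from the initial to the final state.

For a counter $c$ and $a\in\Delta$, include the instructions
$(q_c,\mv{read}_a,\nu,q')$ with $(\nu,q')$ as follows.
\[
\begin{array}{l|l}
\text{action of $a$ on $c$}&(\nu,q')\\ \hline
\text{none}&(\mv{stay},q_c)\\
\text{increment}&(\mv{right},q_c)\\
\text{decrement}&(\mv{left},q_c),\ (\mv{first},\acc)\\
\text{zero test}&(\mv{first},q_c),\ (\mv{left},\acc)
\end{array}
\]
Until the first illegal action on $c$, the position of the second head is the
value of $c$. This is at most the position of the first head, so there is always
room for an increment. Thus this branch accepts exactly when $w$ contains an
illegal action on $c$.
\end{proof}

We fix $M$ and this checker until Section~\ref{sec:proof}.

\section{Step 2. Reading a tape in one ternary relation}\label{sec:tape}

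Take as \emph{labels} the letters in $\Delta$, two symbols $q^+,q^-$ for each
$q\in S$, and two further symbols $\mv{start},\mv{end}$. Identify the labels
with $1,\dots,m$. In any $\bB$ put $O_i=\Diamond_i(\top,\top)$, the set of
elements occurring in position $i$ of a triple, and define
\[
D_0=O_3,\qquad D_j=\Diamond_2(D_{j-1},\top),\qquad
L_j=\Diamond_3(D_j,\top)\qquad(1\leq j\leq m).
\]
There is an \emph{arrow} $a\xrightarrow{\lambda}b$ if $(u,a,b)\in R$ for some
$u\in L_\lambda$. All of the following notions depend only on the arrows. The
letter $\eps$ always denotes a sign.

\begin{defn}\label{defn:tape}\leavevmode
\begin{enumerate}
\item An element $u$ is a \emph{$q^\eps$-flag at $p$} if
$u\xrightarrow{q^\eps}p$. Let $F^\eps$ be the set of elements that are
$q^\eps$-flags at some $p$ for some $q$, and let $F=F^+\cup F^-$.
\item An element $p$ is a \emph{cell} if there is a $q^\eps$-flag at $p$ for
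every $q$ and $\eps$. Let $Z$ be the set of cells. Let $T^-$ and $T^+$ be the
sets of cells that receive an arrow labelled $\mv{start}$ and $\mv{end}$
respectively.
\item The \emph{moves} of $\bB$ are relations on $Z$. The moves $\mv{stay}$,
$\mv{first}$ and $\mv{last}$ are the identity relations on $Z$, $T^-$ and $T^+$.
The move $\mv{read}_a$ consists of the pairs of cells with
$p\xrightarrow{a}p'$. As before, $\mv{right}=\bigcup_a\mv{read}_a$ and
$\mv{left}$ is its converse. We write $\mv{step}^+=\mv{right}$ and
$\mv{step}^-=\mv{left}$.
\item A \emph{crossing} of length $n\geq0$ is a sequence of cells
$p_0,\dots,p_n$ with $p_0\in T^-$, $p_n\in T^+$ and
$(p_{i-1},p_i)\in\mv{right}$ for $1\leq i\leq n$.
\item The members of $F\times Z\times Z$ are called \emph{working triples},
whether or not they lie in $R$.
\end{enumerate}
\end{defn}

The sources of $\lambda$-arrows ending in $X$ form the set
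$\Diamond_2(L_\lambda,X)$, and the targets of $\lambda$-arrows starting in $X$
form $\Diamond_3(L_\lambda,X)$. Hence $F^\eps$, $Z$ and $T^\eps$ are given by
tree terms, as is the preimage $\mu^{-1}(X)$ of a set under any move $\mu$.
Arrows, and so crossings, are preserved by homomorphisms.

The computation will be stored in working triples. The next lemma shows that
storing it does not disturb the tape.

\begin{lem}\label{lem:stable}
Suppose that $\bC$ satisfies $Z\cap O_1=\varnothing$ and
$F\cap O_3=\varnothing$, and that $\bC'$ is obtained by adding working triples
of $\bC$ to its relation. Then $\bC'$ has the same arrows as $\bC$ and satisfies
the same two conditions.
\end{lem}

\begin{proof}
Let $F$ and $Z$ refer to $\bC$. Each cell is the target of an arrow, so
$Z\subseteq O_3^{\bC}$. Hence $O_3^{\bC'}=O_3^{\bC}$ and $F\cap Z=\varnothing$.
As $O_1^{\bC'}\subseteq O_1^{\bC}\cup F$, no element of $Z$ is the first entry
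of a triple of $\bC'$. Also, a triple of $\bC'$ whose second or third entry is
outside $Z$ belongs to $\bC$.

These two observations give, by induction on $j$,
\[
D_j^{\bC'}\setminus Z=D_j^{\bC}\setminus Z\qquad\text{and then}\qquad
L_j^{\bC'}\setminus Z=L_j^{\bC}\setminus Z.
\]
Indeed, a triple witnessing the membership of an element outside $Z$ belongs to
$\bC$, and its first entry is again outside $Z$.

Now let $(u,a,b)$ witness a $\lambda$-arrow of $\bC'$. Then $u\notin Z$, so
$u\in L_\lambda^{\bC}\subseteq O_3^{\bC}$, and hence $u\notin F$. Thus the triple
is not new, and it witnesses the same arrow in $\bC$. So the arrows agree. In
particular $F$ and $Z$ are unchanged, and the two conditions for $\bC'$ have
been shown above.
\end{proof}

\section{Step 3. Clocked rules}\label{sec:rules}

Let $\Sigma$ consist of the following four prohibitions and three rules.
\begin{itemize}
\item[(P1)] $Z\cap O_1=\varnothing$.
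\item[(P2)] $F\cap O_3=\varnothing$.
\item[(P3)] $F^+\cap F^-=\varnothing$.
\item[(P4)] No $\acc^+$-flag or $\acc^-$-flag lies in $O_1$.
\item[(R1)] (Start.) If $p\in T^-$ and $u$ is a $q_0^+$-flag at $p$, then
$(u,p,p)\in R$.
\item[(R2)] (Tick.) If $(u,x,z)\in R$, $u\in F^\eps$, $z\in Z$ and
$(x,x')\in\mv{step}^\eps$, then $(u,x',z)\in R$.
\item[(R3)] (Compute and turn.) Let $(q,\mu,\nu,q')\in I$. Suppose that
$(u,x,z)\in R$, that $x\in T^\eps$, and that $u$ is a $q^\eps$-flag at $p$. If
$(p,p')\in\mu$, $(z,z')\in\nu$ and $u'$ is a $(q')^{-\eps}$-flag at $p'$, then
$(u',x,z')\in R$.
\end{itemize}
In a triple $(u,x,z)$, the flag $u$ records the state and the first head, and
$z$ is the second head. The entry $x$ is the clock. It travels in the direction
given by the sign of $u$, and an instruction can be executed only when it
reaches the end of the tape. The conclusion of each rule is a working triple.

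\begin{defn}
Let $\K$ be the class of models of $\Sigma$ that contain no crossing.
\end{defn}

Each of the conditions in Definition~\ref{defn:tape}(1)--(3) is expressed by a
finite disjunction of existentially quantified conjunctions of atomic
formul{\ae}, each conjunction being connected. So $\Sigma$ is equivalent to a
finite set of universal Horn sentences with connected premises. The same is true
of the absence of crossings of any one length. Consequently $\K$ is a universal
Horn class closed under disjoint unions. Membership of a finite structure in
$\K$ can be tested in polynomial time.

\begin{lem}\label{lem:simulate}
Let $p_0,\dots,p_n$ be a crossing in a model of $\Sigma$, with
$(p_{i-1},p_i)\in\mv{read}_{a_i}$ for $1\leq i\leq n$. Then $w=a_1\dots a_n$ is
a run of $M$.
\end{lem}

\begin{proof}
The map $i\mapsto p_i$ preserves all moves. We claim that for every
configuration $(q,i,j)$ reachable on $w$, there are a sign $\eps$ and a
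$q^\eps$-flag $u$ at $p_i$ such that $(u,x,p_j)\in R$, where $x=p_0$ if
$\eps=+$ and $x=p_n$ if $\eps=-$.

For $(q_0,0,0)$ this follows from (R1). Assume it for $(q,i,j)$, and let an
instruction lead to $(q',i',j')$. Applying (R2) $n$ times moves $x$ to the
opposite end $x'$ of the crossing, and $x'\in T^\eps$. As $p_{i'}$ is a cell,
there is a $(q')^{-\eps}$-flag $u'$ at $p_{i'}$. Now (R3) gives
$(u',x',p_{j'})\in R$, proving the claim.

By the claim and (P4), the checker does not accept $w$. So $w$ is a run by
Lemma~\ref{lem:checker}.
\end{proof}

\begin{lem}\label{lem:fb}
If $M$ has finitely many runs, then $\K$ is finitely axiomatisable. If $M$ has
no runs, then $\K$ is axiomatised by $\Sigma$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:simulate}, it suffices to add to $\Sigma$ the absence of
crossings of length $n$, for each $n$ that is the length of a run.
\end{proof}

\section{Step 4. All or nothing}\label{sec:AoN}

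We now show that $\K$ has a finite generator, whatever $M$ does. A quotient of a
member of $\K$ need not be closed under the rules, so we shall have to close it
again. To control this, we first record the reasons why a missing triple cannot
be derived.

For an instruction $\iota=(q,\mu,\nu,q')$ and a sign $\eps$, define the tree
term
\[
\pre_{\iota,\eps}(U)=
\Diamond_2\bigl(L_{q^{-\eps}},\,\mu^{-1}(\Diamond_3(L_{(q')^\eps},U))\bigr).
\]
Its value is the set of $q^{-\eps}$-flags at cells $p$ for which there are a
pair $(p,p')\in\mu$ and a $(q')^\eps$-flag at $p'$ lying in $U$.

\begin{defn}
A \emph{box} is a triple $(U,X,Y)$ of subsets of $B$, together with a sign. It
\emph{contains} the triples in $U\times X\times Y$. A family of boxes is a
\emph{barrier} if each of its boxes $(U,X,Y)$, of sign $\eps$ say, satisfies the
following.
\begin{itemize}
\item[(B1)] $U\subseteq F^\eps$ and $U\cap\Diamond_1(X,Y)=\varnothing$. The
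latter says that the box contains no triple of $R$.
\item[(B2)] $T^-\cap X\cap Y\cap\Diamond_3(L_{q_0^+},U)=\varnothing$.
\item[(B3)] $(\mv{step}^\eps)^{-1}(X)\subseteq X$.
\item[(B4)] Either $X\cap T^{-\eps}=\varnothing$, or for each
$\iota=(q,\mu,\nu,q')\in I$ the family has a box $(U',X',Y')$ with
\[
\pre_{\iota,\eps}(U)\subseteq U',\qquad X\cap T^{-\eps}\subseteq X',\qquad
\nu^{-1}(Y)\subseteq Y'.
\]
\end{itemize}
\end{defn}

\begin{lem}\label{lem:close}
Let $\bC$ be a finite structure satisfying \textup{(P1)--(P3)}, and let $\bC^*$
be its closure under \textup{(R1)--(R3)}. Then $\bC^*$ is obtained by adding
working triples of $\bC$, has the same arrows as $\bC$, and satisfies
\textup{(P1)--(P3)}. Every barrier of $\bC$ is a barrier of $\bC^*$.
\end{lem}

\begin{proof}
Add the derived triples one at a time. Lemma~\ref{lem:stable} shows at each
stage that the arrows and (P1)--(P3) are unchanged. So are (B2)--(B4) and the
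first part of (B1), as these depend only on the arrows and the boxes.

Suppose that some added triple lies in a box of the barrier. Consider the first
such triple, and let $(U,X,Y)$ be its box, of sign $\eps$. It did not come from
(R1), by (B2).

If it is $(u,x',z)$, obtained from $(u,x,z)$ by (R2), then
$u\in U\subseteq F^\eps$. By (P3) the rule was used with sign $\eps$. By (B3)
the earlier triple $(u,x,z)$ lies in the same box, a contradiction.

If it is $(u',x,z')$, obtained from $(u,x,z)$ by (R3) with instruction
$\iota=(q,\mu,\nu,q')$, then $u'\in F^\eps$. By (P3) the rule was used with sign
$-\eps$. Hence $u\in\pre_{\iota,\eps}(U)$, $x\in X\cap T^{-\eps}$ and
$z\in\nu^{-1}(Y)$. By (B4) the earlier triple lies in a box of the barrier,
again a contradiction.
\end{proof}

The clock is used in the next lemma, where it bounds the number of boxes. For
$X\subseteq Z$, let $X^{[\eps]}$ be the set of cells from which some walk along
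$\mv{step}^\eps$, possibly of length zero, reaches $X$. Let $G^\eps$ be the set
of $\acc^\eps$-flags.

\begin{lem}\label{lem:barrier}
Let $\bB\in\K$ and $\vec{b}=(b_1,b_2,b_3)\in B^3$. There is a barrier with at
most $3(1+|I|)$ boxes that includes $(G^+,Z,Z)$ and $(G^-,Z,Z)$. If $\vec{b}$ is
a working triple outside $R$, the barrier can be chosen so that one of its boxes
contains $\vec{b}$.
\end{lem}

\begin{proof}
Take as \emph{roots} the two boxes $(G^\eps,Z,Z)$, of sign $\eps$. If $\vec{b}$
is a working triple outside $R$, with $b_1\in F^\eps$, add a third root
$(\{b_1\},\{b_2\}^{[\eps]},\{b_3\})$ of sign $\eps$. For each root $(U,X,Y)$ of
sign $\eps$ and each $\iota=(q,\mu,\nu,q')\in I$, add the \emph{child}
\[
\bigl(\pre_{\iota,\eps}(U),\ (X\cap T^{-\eps})^{[-\eps]},\ \nu^{-1}(Y)\bigr),
\qquad\text{of sign }-\eps.
\]

The first part of (B1) is clear. The roots contain no triple of $R$: use (P4)
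for the first two and (R2) for the third. Suppose that a child contains
$(u,x,z)\in R$. Repeated use of (R2) gives $(u,x_0,z)\in R$ for some
$x_0\in X\cap T^{-\eps}$. Then (R3), with sign $-\eps$, gives a triple
$(u',x_0,z')\in R$ in the root, which is impossible. This proves (B1).
Condition (B2) follows from (B1) and (R1), and (B3) holds by construction.

The children supply (B4) for the roots. For a child, of sign $-\eps$, the first
alternative of (B4) asks that
\[
(X\cap T^{-\eps})^{[-\eps]}\cap T^{\eps}=\varnothing.
\]
An element of this intersection would begin a walk along $\mv{step}^{-\eps}$
from $T^\eps$ to $T^{-\eps}$. That walk is a crossing if $\eps=-$, and the
reverse of a crossing if $\eps=+$. As $\bB\in\K$, there is no such walk.
\end{proof}

\begin{lem}\label{lem:separate}
One can compute from $M$ an integer $N$ with the following property. For every
$\bB\in\K$ and $\vec{b}=(b_1,b_2,b_3)\in B^3$, there is a homomorphism $h$ from
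$\bB$ to a member $\bC^*$ of $\K$ with at most $N$ elements, such that
\begin{enumerate}
\item $h^{-1}(h(b_i))=\{b_i\}$ for $i=1,2,3$;
\item if $\vec{b}\notin R^{\bB}$, then $h(\vec{b})\notin R^{\bC^*}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the barrier from Lemma~\ref{lem:barrier}, and put $W=(T^+)^{[+]}$. Since
$\bB$ has no crossing,
\[
T^+\subseteq W,\qquad \mv{right}^{-1}(W)\subseteq W,\qquad
W\cap T^-=\varnothing.\tag{$\dagger$}\label{eq:W}
\]
Conversely, a structure having a subset that satisfies \eqref{eq:W} has no
crossing.

Use set variables for $W$, for the three singletons $\{b_i\}$, and for the sides
of $3(1+|I|)$ boxes. Variables that are not needed are interpreted as
$\varnothing$. Conditions (P1)--(P4), \eqref{eq:W} and (B1)--(B4) are made up of
statements $t\subseteq t'$ and $t=\varnothing$ about tree terms in these
variables. Let $\mathcal{T}$ consist of the variables, the terms for $F$, $Z$
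and $G^\eps$, and all terms occurring in these statements for either choice of
sign for each box, together with all subterms. The set $\mathcal{T}$ is finite
and is computable from $M$ alone. Put $N=2^{|\mathcal{T}|}$.

Let $h\colon\bB\to\bC$ be given by Lemma~\ref{lem:filter}. Then $\bC$ satisfies
(P1)--(P4), it has no crossing, and the images of the boxes form a barrier. The
first two roots map onto the boxes $(G^\eps,Z,Z)$ of $\bC$. Item (1) holds
because the singletons are values of variables.

Let $\bC^*$ be the closure of $\bC$ under the rules. By Lemma~\ref{lem:close} it
satisfies (P1)--(P3) and has no crossing, and each new triple is a working
triple outside all the boxes. In particular no new triple begins with an element
of $G^+\cup G^-$, so (P4) persists. Thus $\bC^*\in\K$.

Suppose that $\vec{b}\notin R^{\bB}$. By (1) and the equality
$R^{\bC}=h(R^{\bB})$, we have $h(\vec{b})\notin R^{\bC}$. If $\vec{b}$ is a
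working triple, then $h(\vec{b})$ lies in a box. Otherwise $h(\vec{b})$ is not a
working triple of $\bC$, since the terms for $F$ and $Z$ are in $\mathcal{T}$.
In neither case is $h(\vec{b})$ added in forming $\bC^*$.
\end{proof}

\begin{defn}
Let $\bA_M$ be the disjoint union of all members of $\K$ whose universe is
$\{1,\dots,j\}$ for some $j\leq N$.
\end{defn}

This structure is computable from $M$. It is nonempty, because a point with the
empty relation lies in $\K$.

\begin{AoNL}\label{lem:AoN}
We have $\Q^+(\bA_M)=\K$. A model of $\Sigma$ without a crossing lies in
$\Q^+(\bA_M)$, and a model with a crossing has no homomorphism to $\bA_M$.
\end{AoNL}

\begin{proof}
As $\K$ is closed under disjoint unions, $\bA_M\in\K$. As $\K$ is a universal
Horn class, $\Q^+(\bA_M)\subseteq\K$. Conversely, let $\bB\in\K$. Each $\bC^*$
in Lemma~\ref{lem:separate} is isomorphic to an induced substructure of $\bA_M$.
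So that lemma gives homomorphisms from $\bB$ to $\bA_M$ separating any pair of
distinct elements and omitting any triple outside $R$. Hence
$\bB\in\Q^+(\bA_M)$. Finally, homomorphisms preserve crossings, and $\bA_M$ has
none.
\end{proof}

This also justifies the remark in Section~\ref{sec:main}. Closing a finite
instance under (R1)--(R3) takes polynomial time and does not change its
homomorphisms to $\bA_M$. The instance is therefore satisfiable exactly when its
closure lies in $\K$.

\section{Step 5. Long runs and parity}\label{sec:parity}

We use two parallel copies of a run, interchanged at chosen places as in the
usual reduction of parity to reachability.

\begin{lem}\label{lem:parity}
Let $w=a_1\dots a_n$ be a run of $M$. There are models $\bB_{w,\sigma}$ of
$\Sigma$, for $\sigma\in\{0,1\}^n$, on a common universe of size $O(n)$, such
that
\begin{enumerate}
\item $\bB_{w,\sigma}$ has a crossing if and only if
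$\sigma_1+\dots+\sigma_n$ is odd, and any crossing consists of $n+1$ distinct
elements;
\item as a function of $\sigma$, the truth value of each statement
$(a,b,c)\in R$ is a constant, some $\sigma_i$, or the negation of some
$\sigma_i$.
\end{enumerate}
The constant in $O(n)$ depends only on $M$.
\end{lem}

\begin{proof}
The universe consists of distinct elements
\[
o,\ o',\quad c_0,\dots,c_m,\quad \ell_1,\dots,\ell_m,\quad
p_{i,\tau},\quad u_{q,\eps,i,\tau},
\]
where $0\leq i\leq n$, $\tau\in\mathbb{Z}_2$, $q\in S$ and $\eps\in\{+,-\}$.
First put into $R$ the triples
\[
(o',o,c_0),\qquad (c_{j-1},c_j,o),\qquad (c_j,o,\ell_j)\qquad(1\leq j\leq m),
\]
and, for all indices for which they are defined, the triples
\begin{gather*}
(\ell_{a_i},\,p_{i-1,\tau},\,p_{i,\tau+\sigma_i}),\qquad
(\ell_{q^\eps},\,u_{q,\eps,i,\tau},\,p_{i,\tau}),\\
(\ell_{\mv{start}},\,o,\,p_{0,0}),\qquad (\ell_{\mv{end}},\,o,\,p_{n,1}).
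\end{gather*}

We determine the arrows of this structure. The only possible first entries are
$o'$, the $c_j$ and the $\ell_j$. The element $o'$ is in no $D_k$, and induction
shows that $c_j\in D_k$ exactly when $j=k$. It follows that $\ell_j\in L_k$
exactly when $j=k$, while $o'$ and the $c_j$ are in no $L_k$. So the
$\lambda$-arrows are exactly those given by the triples beginning with
$\ell_\lambda$.

Thus the flags are the $u_{q,\eps,i,\tau}$, the cells are the $p_{i,\tau}$, and
we have $T^-=\{p_{0,0}\}$ and $T^+=\{p_{n,1}\}$. Conditions (P1)--(P3) and item
(1) follow.

To obtain $\bB_{w,\sigma}$, add the working triple
\[
(u_{q,\eps,i,\tau},\ p_{k,\tau'},\ p_{j,\tau''})
\]
for every configuration $(q,i,j)$ that the checker can reach on $w$, and for all
$\eps,k,\tau,\tau',\tau''$. By Lemma~\ref{lem:stable} the arrows, (P1)--(P3) and
item (1) are unaffected. The added triples do not depend on $\sigma$, so item
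(2) holds.

The added triples are the only ones that begin with a flag. Rule (R1) holds
because $(q_0,0,0)$ is reachable. Rule (R2) holds because the middle entry
ranges over all cells. The map $p_{i,\tau}\mapsto i$ takes each move of the
structure into the corresponding move of $w$, so (R3) holds because a successor
of a reachable configuration is reachable. Finally, $w$ is a run, so the checker
does not reach $\acc$, and (P4) holds.
\end{proof}

\section{Proof of the FBG and corollaries}\label{sec:proof}

\begin{proof}[Proof of the FBG]
Part (1) follows from Lemmas~\ref{lem:fb} and~\ref{lem:AoN}.

For part (2), suppose that $M$ has infinitely many runs. As $\Delta$ is finite,
their lengths are unbounded. By Lemmas~\ref{lem:AoN} and~\ref{lem:parity}, the
structure $\bB_{w,\sigma}$ is a YES instance of $(Y_{\Q},N_{\CSP})$ when
$\sigma$ has even weight, and a NO instance when $\sigma$ has odd weight.
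Suppose that circuits of constant depth and polynomial size solve this promise
problem. Substituting constants and literals as in Lemma~\ref{lem:parity}(2), we
obtain such circuits for the parity of $n$ bits, for infinitely many $n$. This
contradicts H\r{a}stad's theorem \cite{has}: for each fixed $d\geq2$ and all
sufficiently large $n$, circuits of depth $d$ for this function have size
$2^{\Omega(n^{1/(d-1)})}$.

Apart from the one-element total structure, $\Q(\bA_M)$ contains no NO instance,
and it contains every YES instance. So membership in $\Q(\bA_M)$ is not in
$\AC$. First order properties of finite structures are in $\AC$ \cite{imm},
which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For one ternary relation, the FBG and Lemma~\ref{lem:fin} show that all three
properties are $\Sigma^0_2$-hard.

For general $\mathcal{R}$, choose a symbol of arity at least three. Given
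$\bB=\langle B;R\rangle$, form $\bB^\sharp$ by interpreting this symbol as
$\{(a,b,c,\dots,c)\mid(a,b,c)\in R\}$ and all other symbols as empty. The
structures of this form constitute a finitely axiomatisable universal Horn
class. The construction leaves homomorphisms unchanged and commutes with induced
substructures and nonempty products. Hence
$\Q^+(\bA^\sharp)=\{\bB^\sharp\mid\bB\in\Q^+(\bA)\}$, and both parts of the FBG
transfer to $\bA_M^\sharp$.

For the upper bounds, note that membership of a finite structure in $\Q(\bA)$ is
decidable uniformly in $\bA$. Property (2) says that some sentence agrees with
$\Q(\bA)$ on all finite structures, so it is $\Sigma^0_2$. In a relational
signature, a class defined by universal sentences is determined by its finite
members. So property (1) says that some finite set of quasi-identities agrees
with $\Q(\bA)$ on all finite structures, and it too is $\Sigma^0_2$.
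\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Let $M$ be deterministic, with no transition leaving its final state. Then $M$
has at most one run, and it is undecidable whether it has one \cite{min}. If it
has none, then $\Sigma$ axiomatises $\Q^+(\bA_M)$ by Lemmas~\ref{lem:fb}
and~\ref{lem:AoN}. If it has a run $w$ of length $n$, choose $\sigma$ of odd
weight. Then $\bB_{w,\sigma}$ is a model of $\Sigma$ outside $\Q(\bA_M)$. This
proves (1).

In the second case, every substructure of $\bB_{w,\sigma}$ with at most $n$
elements satisfies $\Sigma$ and has no crossing, so lies in $\Q(\bA_M)$. Any
basis of quasi-identities must therefore use more than $n$ variables. As $\bA_M$
is finitely based, a function $f$ as in (2) would give $n<f(|A_M|)$. We could
then decide whether $M$ has a run, a contradiction.
\end{proof}

\section{Discussion and extensions}\label{sec:discuss}

For core templates, Ham and Jackson \cite{HJ} locate the $\AC$ boundary of their
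robust promise problem at bounded width. The FBG shows that no decidable
boundary exists for the plain promise $(Y_{\Q},N_{\CSP})$ over arbitrary finite
templates. The reason can be seen in the proof. The template determines which
instances are satisfiable, but the local rules valid in it go on acting in
unsatisfiable instances. Whether they eventually expose the contradiction can
depend on an arbitrary computation.

We have not settled signatures in which all arities are at most two. Our
construction uses all three coordinates of a triple, two for the heads and one
for the clock, and we see no way to dispense with any of them. Is the finite
basis problem decidable for finite digraphs? The structures $\bA_M$ are also
large, and we have made no attempt to make them cores. It would be interesting
to know what happens for cores, and for two-element templates of unbounded
arity.

\begin{thebibliography}{99}

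\bibitem{barkoz} L. Barto and M. Kozik, Constraint satisfaction problems
solvable by local consistency methods, \emph{J. ACM} 61 (2014), article 3.

\bibitem{BRV} P. Blackburn, M. de Rijke and Y. Venema, \emph{Modal Logic},
Cambridge University Press, 2001.

\bibitem{cai} X. Caicedo, Finitely axiomatizable quasivarieties of graphs,
\emph{Algebra Universalis} 34 (1995), 314--321.

\bibitem{EPTT} P.\,L. Erd\H{o}s, D. P\'alv\"olgyi, C. Tardif and G. Tardos,
Regular families of forests, antichains and duality pairs of relational
structures, \emph{Combinatorica} 37 (2017).

\bibitem{GMSV} H. Gaifman, H. Mairson, Y. Sagiv and M.\,Y. Vardi, Undecidable
optimization problems for database logic programs, \emph{J. ACM} 40 (1993),
683--713.

\bibitem{gor} V.\,A. Gorbunov, \emph{Algebraic Theory of Quasivarieties},
Consultants Bureau, 1998.

\bibitem{HJ} L. Ham and M. Jackson, All or nothing: toward a promise problem
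dichotomy for constraint problems, arXiv preprint, November 2016.

\bibitem{HJhyp} L. Ham and M. Jackson, Axiomatisability and hardness for
universal Horn classes of hypergraphs, \emph{Algebra Universalis} 79 (2018);
arXiv:1704.02099.

\bibitem{har} J. Hartmanis, Context-free languages and Turing machine
computations, \emph{Proc. Sympos. Appl. Math.} 19 (1967), 42--51.

\bibitem{has} J. H\r{a}stad, Almost optimal lower bounds for small depth
circuits, \emph{Proc. STOC 1986}, 6--20.

\bibitem{iba} O.\,H. Ibarra, Restricted one-counter machines with undecidable
universe problems, \emph{Math. Systems Theory} 13 (1979), 181--186.

\bibitem{imm} N. Immerman, \emph{Descriptive Complexity}, Springer, 1999.

\bibitem{JMM} J. Je\v{z}ek, M. Mar\'oti and R. McKenzie, The finite
quasi-equational base problem, lecture at the Conference on Universal Algebra
and Lattice Theory, Szeged, July 2002.

\bibitem{LLT} B. Larose, C. Loten and C. Tardif, A characterisation of
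first-order constraint satisfaction problems, \emph{Log. Methods Comput. Sci.}
3(4) (2007).

\bibitem{marmck} M. Mar\'oti and R. McKenzie, Finite basis problems and results
for quasivarieties, \emph{Studia Logica} 78 (2004), 293--320.

\bibitem{mck} R. McKenzie, Tarski's finite basis problem is undecidable,
\emph{Internat. J. Algebra Comput.} 6 (1996), 49--104.

\bibitem{min} M.\,L. Minsky, \emph{Computation: Finite and Infinite Machines},
Prentice-Hall, 1967.

\bibitem{soa} R.\,I. Soare, \emph{Recursively Enumerable Sets and Degrees},
Springer, 1987.

\end{thebibliography}

\end{document}
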